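# Embedded minimal surfaces of genus g with g + 2 ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge 1$ we construct a properly embedded minimal surface in $\mathbb R^3$ with genus $g$ and $g+2$ ends. This is the extremal case of the existence assertion in the Hoffman–Meeks conjecture. We also prove the conjecture of Weber and Wolf that their surfaces $\mathrm{DH}_{m,n}$ are embedded.

## 1. Introduction

Hoffman and Meeks conjectured that an orientable surface of genus $g$ with $r>2$ ends can be properly minimally embedded in $\mathbb R^3$ if and only if $r\le g+2$; see [MPR, Conjecture 1.1]. The main known results are these.

- Costa [C] and Hoffman–Meeks [HM] realized $r=3$ for all $g\ge1$. Wohlgemuth [W] constructed examples with four ends, including one of genus two.
- Kapouleas [K] and Traizet [T] constructed embedded examples with arbitrarily many ends, but with genus large compared with the number of ends.
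- Weber and Wolf [WW] introduced immersed surfaces $\mathrm{DH}_{m,n}$, $n\ge m\ge1$, of genus $m+n+1$ with $2m+3$ ends. For $m=n$ these have $r=g+2$ with $g$ odd. They showed embeddedness outside a compact set and conjectured that the surfaces are embedded. They did not treat $r=g+2$ with $g$ even.
- Meeks, Pérez and Ros [MPR] proved that $r$ is bounded in terms of $g$. They also record that the embeddedness of the Weber–Wolf surfaces is unproved.

To my knowledge, no surface with $r=g+2$ had been proved to be embedded for any $g\ge3$.

**Theorem A.** *For all integers $p\ge1$ and $k\ge2$ there is a connected, properly embedded minimal surface in $\mathbb R^3$ of finite total curvature and genus $(k-1)p$, with two catenoidal ends, $p$ planar ends and $k$ vertical planes of symmetry.*

*In particular, taking $k=2$, every genus $g\ge1$ occurs with $g+2$ ends.*

So the bound conjectured by Hoffman and Meeks cannot be lowered in any genus. The surfaces come from the Weierstrass data (1) below, and their embeddedness is a case of the following result.

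**Theorem B.** *Every solution of the period problem (P) for the data (1) gives a properly embedded minimal surface. In particular, every Weber–Wolf surface $\mathrm{DH}_{m,n}$ is embedded.*

We do not use the existence theorem of [WW], and we make no existence claim of our own for $n>m$. We also do not address the inequality $r\le g+2$ itself.

**Method.** Our use of sign changes to solve the period problem is in the spirit of Simões and Ramos Batista [SR]. They add handles to a triply periodic Costa surface by inserting factors into a product formula for the Gauss map on a cyclic branched cover. They solve one period condition by a change of sign, and then examine the second only on the zero set of the first, near degenerate limits.

Here we insert $p$ pairs of factors, each pair adding a planar end and $k-1$ handles. The period conditions split into two blocks. The first block changes sign across a suitable box. The signs of the second are needed only on the zero set of the first, where they follow from a degenerate limit of the Costa data.

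To estimate the periods we use the flat structures and extremal length, an idea due to Weber and Wolf [WW]. Embeddedness comes from the maximum principle, applied to the Jacobi field of rotations about the vertical axis.

## 2. The Weierstrass data

Fix $k\ge2$, and put $\alpha=1/k$ and $\omega=e^{i\pi\alpha}$. Let $p,q\ge1$ have the same parity. Choose
$$\lambda>0,\qquad 0<s_1<\dots<s_p,\qquad 0<t_1<\dots<t_q .$$
On the upper half-plane $\mathbb H$ define, with principal branches,
$$
G(z)=\lambda z^{\alpha}\prod_{j=1}^p\Big(1-\frac z{s_j}\Big)^{(-1)^j(1+\alpha)}\prod_{j=1}^q\Big(1+\frac z{t_j}\Big)^{(-1)^{j+1}(1-\alpha)},\qquad \text{height differential } \frac{dz}{z}. \tag{1}
$$
Write $\log G=u+i\theta$ and $\log z=h+iy$, with $0<y<\pi$.

We regard $\overline{\mathbb H}=\mathbb H\cup\mathbb R\cup\{\infty\}$ as a closed disc. Its *vertices* are $0$, $\infty$, the $s_j$ and the $-t_j$. Put $s_0=t_0=0$ and $s_{p+1}=t_{q+1}=\infty$. The *outer edges* are $O_j=[s_j,s_{j+1}]$ and the *inner edges* are $I_j=[-t_{j+1},-t_j]$. The bounded harmonic function $\theta$ is constant on each open edge:

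| edge | $O_j$, $j$ even | $O_j$, $j$ odd | $I_j$, $j$ even | $I_j$, $j$ odd |
|---|---|---|---|---|
| $\theta$ | $0$ | $\pi+\pi\alpha$ | $\pi\alpha$ | $\pi$ |
| type | A | B | B | A |

Hence $0<\theta<\pi+\pi\alpha$ in $\mathbb H$. At every vertex an edge of type A meets an edge of type B.

Define
$$
F_+=\int G\,\frac{dz}z,\qquad F_-=\overline{\int G^{-1}\frac{dz}z},\qquad Z=\tfrac12(F_+-F_-),\qquad X=(Z,h)\in\mathbb C\times\mathbb R .
$$
Then
$$
Z_h=e^{i\theta}\sinh u,\qquad Z_y=ie^{i\theta}\cosh u. \tag{2}
$$
Thus $X$ is a conformal minimal immersion with unit normal $N=(e^{i\theta}\operatorname{sech}u,\,-\tanh u)$. The map $Z$ sends each open edge into a line parallel to $\mathbb R$ (type A) or to $\omega\mathbb R$ (type B). The period problem is the following condition.

> **(P)** The constant of integration can be chosen so that $Z$ maps all open edges of type A into $\mathbb R$, and all open edges of type B into $\omega\mathbb R$.

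For $k=2$, $p=2m+1$ and $q=2n+1$, these are, up to normalization, the data and period conditions for a quarter of $\mathrm{DH}_{m,n}$ [WW, §§3.6–3.7].

**Proposition 1.** *If (P) holds, then $X$ extends by reflection to a proper minimal immersion of finite total curvature. The surface is connected, has genus $(k-1)(p+q)/2$, and has $p$ planar and two catenoidal ends.*

*Proof.* Let $\sigma_A,\sigma_B$ be the reflections in the vertical planes over $\mathbb R$ and $\omega\mathbb R$. They generate a dihedral group $\Gamma$ of order $2k$. Form $\overline M$ from $\Gamma\times\overline{\mathbb H}$ by identifying $(\gamma,z)$ with $(\gamma\sigma_A,z)$ along closed edges of type A, and with $(\gamma\sigma_B,z)$ along closed edges of type B.

Send $(\gamma,z)$ to $z$ if $\gamma$ is a rotation, and to $\bar z$ otherwise. This makes $\overline M$ a connected $k$-sheeted cover of the sphere, totally branched over the $p+q+2$ vertices and unbranched elsewhere. The Riemann–Hurwitz formula gives the genus.

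Set $X(\gamma,z)=\gamma X(z)$. By (P) and (2), each open edge is mapped into its mirror plane, and $X_y$ is perpendicular to that plane there. By Schwarz reflection, $X$ is a conformal minimal immersion away from the vertices.

At a vertex $v$ use the coordinate $\zeta$ with $\zeta^k=z-v$, or $\zeta^k=1/z$ if $v=\infty$. Note that $G\sim cz^{\pm\alpha}$ at $\infty$, because $p\equiv q \pmod 2$. The forms $G\,dz/z$ and $G^{-1}dz/z$ have the following pairs of orders in $\zeta$:
$$
\{0,\,2k-2\}\text{ at }-t_j,\qquad \{-2,\,2k\}\text{ at }s_j,\qquad \{-2,\,0\}\text{ at }0\text{ and }\infty .
$$
So $X$ extends as an immersion over $-t_j$, and $Z(-t_j)=0$ by (P).

At each other vertex, the form with a pole is $\zeta^{-2}d\zeta$ times a power series in $\zeta^k$, so it has no residue. Therefore $Z$ or $\bar Z$ equals $c/\zeta$ plus a smooth function, with $c\ne0$. In particular,
$$
Z\text{ maps a small punctured disc about this vertex diffeomorphically onto a neighbourhood of }\infty\text{ in }\mathbb C. \tag{3}
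$$
The height is $\log s_j+O(|\zeta|^k)$ at $s_j$, and $\pm k\log|\zeta|$ at $0$ and $\infty$. These vertices are thus planar and catenoidal ends respectively, and $X$ is proper. The Gauss map extends meromorphically to $\overline M$, so the total curvature is finite. ∎

## 3. Embeddedness

Assume (P) throughout this section. Put
$$\ell_A=\operatorname{Im}Z,\qquad \ell_B=-\operatorname{Im}(\bar\omega Z).$$
Both are positive exactly when $0<\arg Z<\pi\alpha$.

**Lemma 2.** *We have $\ell_A>0$ on $\mathbb H$ and on the open edges of type B. Likewise $\ell_B>0$ on $\mathbb H$ and on the open edges of type A.*

*Proof.* Let $\partial_\nu$ be the inward derivative, which is $\partial_y$ on outer edges and $-\partial_y$ on inner edges. By (2) and the table, $\partial_\nu Z=i\cosh u$ on type A, and $\partial_\nu Z=-i\omega\cosh u$ on type B. Since $\alpha\le\frac12$,
$$
\partial_\nu\ell_A=\cosh u>0\ \text{ on type A},\qquad \partial_\nu\ell_A=-\cos(\pi\alpha)\cosh u\le0\ \text{ on type B}. \tag{4}
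$$
The same holds for $\ell_B$ with the types exchanged, so it suffices to treat $\ell_A$.

Consider a small open half-disc in $\mathbb H$ about an end. Its points are fixed by no reflection in $\Gamma$. By (3), $Z$ is injective near that end in $\overline M$, and $Z$ commutes with $\Gamma$. Hence no point of the half-disc is mapped to a mirror line, and $\ell_A$ has a strict sign there. The half-disc borders an edge of type A, where $\ell_A=0$, so by (4) the sign is positive.

Now suppose $\ell_A\le0$ at some point of $\mathbb H$ or of an open edge of type B. The function $\ell_A$ is continuous away from the ends, nonnegative near the ends, and zero on edges of type A. So it attains its global minimum in $\mathbb H$ or on an open edge of type B. The first case is impossible for a nonconstant harmonic function. In the second, Hopf's boundary lemma gives $\partial_\nu\ell_A>0$, contrary to (4). ∎

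The main point is that the distance to the axis is monotone along each horizontal section of the fundamental piece.

**Lemma 3.** *We have $\partial_y|Z|^2<0$ in $\mathbb H$.*

*Proof.* By Lemma 2 we can write $Z=|Z|e^{i\varphi}$ in $\mathbb H$, with $0<\varphi<\pi\alpha$. Let
$$
J=\langle (iZ,0),N\rangle=|Z|\operatorname{sech}u\,\sin(\theta-\varphi).
$$
By (2), $\partial_y|Z|^2=-2J\cosh^2u$, so we must show that $J>0$. Being the normal component of a Killing field, $J$ solves the Jacobi equation. In the coordinates $(h,y)$ this reads
$$
\Delta J+2|\nabla\theta|^2\operatorname{sech}^2u\;J=0. \tag{5}
$$

First, $J$ extends continuously by zero to the whole boundary of $\overline{\mathbb H}$:

- On an open edge, $Z$ is a real multiple of $e^{i\theta}$.
- At $-t_j$ we have $Z\to0$.
- At $s_j$ we have $|Z|=O(|z-s_j|^{-\alpha})$ and $\operatorname{sech}u=O(|z-s_j|^{1+\alpha})$.
- At $0$ and $\infty$, integrating $G\sim cz^{\pm\alpha}$ gives $Z=\pm(2\alpha)^{-1}e^{|u|+i\theta}(1+o(1))$. So $|Z|\operatorname{sech}u$ is bounded and $\sin(\theta-\varphi)\to0$.

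Next, at points of $\mathbb H$ with $\pi\alpha\le\theta\le\pi$ we have $0<\theta-\varphi<\pi$, and hence $J>0$.

It remains to treat a component $U$ of $\{\theta<\pi\alpha\}$ or of $\{\theta>\pi\}$. On $U$, the function $\theta$ takes values in $(0,\pi\alpha)$ or in $(\pi,\pi+\pi\alpha)$. Let $\theta_0$ be the midpoint of that interval, so that $|\theta-\theta_0|\le\pi/4$. Then
$$
v=\cos\big(\sqrt2\,(\theta-\theta_0)\big)\ \ge\ \cos(\sqrt2\,\pi/4)>0\quad\text{on }U .
$$
Since $\theta$ is harmonic, $\Delta v=-2|\nabla\theta|^2v$. By (5), the quotient $\psi=J/v$ satisfies
$$
\Delta\psi+2\,\nabla\log v\cdot\nabla\psi-2|\nabla\theta|^2\tanh^2u\;\psi=0 .
$$
The zeroth-order coefficient is nonpositive.

The function $\psi$ extends continuously to the compact closure of $U$ in $\overline{\mathbb H}$. It vanishes at boundary points of $U$ outside $\mathbb H$. It is positive on $\partial U\cap\mathbb H$, where $\theta\in\{\pi\alpha,\pi\}$. This last set is nonempty, because the boundary values of $\theta$ show that $U\neq\mathbb H$. The strong maximum principle now gives $\psi>0$ in $U$. ∎

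**Proof of Theorem B.** The height of $X(z)$ determines $|z|$. By Lemma 3, $|Z|$ is strictly monotone along each semicircle $|z|=\text{const}$, including any endpoint that is not an end. So $X$ is injective on $\overline{\mathbb H}$ minus the ends. By Lemma 2, its image lies in the closed wedge $0\le\arg Z\le\pi\alpha$, which meets each $\Gamma$-orbit exactly once.

Suppose $\gamma X(z)=\gamma'X(z')$. Then $X(z)=X(z')$, so $z=z'$ and $\gamma^{-1}\gamma'$ fixes $X(z)$. By Lemma 2, the stabilizer of $X(z)$ is trivial for $z\in\mathbb H$. It is $\{1,\sigma_A\}$ or $\{1,\sigma_B\}$ on an open edge of the corresponding type, and it is $\Gamma$ for $z=-t_j$. In every case $(\gamma,z)$ and $(\gamma',z)$ are the same point of $\overline M$.

Thus the proper immersion of Proposition 1 is injective, and so it is an embedding. ∎

## 4. The period problem as a comparison of two polygons

From now on $q=p$. To prove Theorem A it remains to solve (P).

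### 4.1 The polygons

Put $d_j=\omega$ for even $j$ and $d_j=-1$ for odd $j$. Given positive numbers $a_1,b_1,\dots,a_p,b_p$, define points of $\mathbb C$ by $Q_0=0$ and
$$
H_j=Q_{j-1}+a_jd_{j-1},\qquad P_j=Q_{j-1}+b_jd_j,\qquad Q_j=Q_{j-1}+a_jd_{j-1}+b_jd_j .
$$
Let $R_j$ be the parallelogram $Q_{j-1}H_jQ_jP_j$. Its angles at $H_j$ and $P_j$ equal $\pi\alpha$.

Write $C(v,w)$ for the closed cone spanned by $v$ and $w$. For $1\le j\le p$ set
$$
L_j=\overline{\big(P_j+C(-d_j,d_{j-1})\big)\setminus R_j},\qquad S_j^-=Q_{j-1}+C(-d_{j-1},d_j),\qquad S_j^+=Q_j+C(-d_{j-1},d_j),
$$
where the bar denotes closure. So $L_j$ is a sector of angle $\pi\alpha$ with the parallelogram $R_j$ removed from its tip. Put also $L_0=S_1^-$ and $L_{p+1}=S_p^+$. Then $S_j^\pm\subset L_{j\pm1}$ for $1\le j\le p$.

We build two abstract flat surfaces from these pieces:

- $\Omega^+=L_1\cup R_2\cup L_3\cup\cdots$ uses the $L_j$ with $j$ odd and the $R_j$ with $j$ even.
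- $\Omega^-=L_0\cup R_1\cup L_2\cup\cdots$ uses the $L_j$ with $j$ even and the $R_j$ with $j$ odd.

In each, $R_j$ is glued to $L_{j-1}$ along $[Q_{j-1},P_j]$ and to $L_{j+1}$ along $[P_j,Q_j]$. There are no other identifications, although pieces may overlap in the plane. Glued pieces lie on opposite sides of their common segment. Hence the inclusions of the pieces define a *developing map* to $\mathbb C$, which is a local isometry in the interior.

Add one point at infinity to each piece $L_j$. Near that point the piece is the end of a sector, so each of $\Omega^\pm$ becomes conformally a closed disc. For $1\le j\le p$ we mark the following boundary points. As usual, a vertex at infinity is assigned a negative angle.

| | polygon containing $R_j$ | polygon containing $L_j$ |
|---|---|---|
| $\hat P_j$ | $P_j$, angle $(2+\alpha)\pi$ | infinity of $L_j$, angle $-\alpha\pi$ |
| $\hat H_j$ | $H_j$, angle $\alpha\pi$ | $H_j$, angle $(2-\alpha)\pi$ |

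There are two more marked points. The point $\hat P_0=\hat H_0$ is $Q_0$ in $\Omega^+$, with angle $\alpha\pi$, and is the infinity of $L_0$ in $\Omega^-$, with angle $-\alpha\pi$. Similarly, $\hat P_{p+1}=\hat H_{p+1}$ is either $Q_p\in L_p$ or the infinity of $L_{p+1}$.

There are no other corners, since at a glued point $Q_j$ the angles $\pi\alpha$ and $\pi-\pi\alpha$ add up to $\pi$. The cyclic order of the marked points is
$$\hat P_0,\ \hat P_1,\ \dots,\ \hat P_{p+1},\ \hat H_p,\ \dots,\ \hat H_1 .$$
We call the sides $O_j=[\hat P_j,\hat P_{j+1}]$ and $I_j=[\hat H_j,\hat H_{j+1}]$. In **both** polygons,
$$
O_j\text{ develops into the line }Q_j+\mathbb Rd_{j+1},\qquad I_j\text{ develops into the line }Q_j+\mathbb Rd_j. \tag{6}
$$

**Lemma 4.** *If an anticonformal map $\Omega^+\to\Omega^-$ preserves all marked points, then (P) has a solution with $q=p$.*

*Proof.* In both polygons the side $O_0$, traversed from $\hat P_0$ to $\hat P_1$, has direction $+1$. The polygon $\Omega^+$ lies to its left and $\Omega^-$ lies to its right. By hypothesis we can therefore parametrize $\Omega^+$ conformally and $\Omega^-$ anticonformally by $\mathbb H$, so that $\hat P_j$ and $\hat H_j$ correspond to the same points $s_j$ and $-t_j$ in both. We normalize by $s_0=0$ and $s_{p+1}=\infty$.

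Let $F_\pm$ be these parametrizations followed by the developing maps. Let $G_1$ be the function (1) with $\lambda=1$. The Schwarz–Christoffel formula, whose proof by reflection applies equally to immersed polygons, and the list of angles give
$$
zF_+'=c_+G_1,\qquad z\,(\overline{F_-})'=c_-/G_1 .
$$
The direction of $O_0$ shows that $c_\pm>0$.

Rescale all $a_j,b_j$ by a common factor so that $c_+c_-=1$, and put $\lambda=c_+$. Then $F_\pm$ are the maps of Section 2. By (6), they send each edge into one and the same line. This line is parallel to $\mathbb R$ for type A and to $\omega\mathbb R$ for type B. So $Z=\frac12(F_+-F_-)$ satisfies (P). ∎

### 4.2 The equations

Let $E=[x_1,x_2]$ and $E'=[x_3,x_4]$ be disjoint boundary arcs of a conformal disc, with $x_1,\dots,x_4$ in cyclic order. After uniformizing by a round disc or a half-plane, put
$$
\chi(E,E')=\frac{|x_1-x_2|\,|x_3-x_4|}{|x_2-x_3|\,|x_4-x_1|}.
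$$
The *modulus* of a curve family is the infimum of the areas of the conformal Borel metrics in which every curve of the family has length at least one. Let $\operatorname{Mod}(E,E')$ be the modulus of the family of curves joining $E$ to $E'$. We use these standard facts [A, LV].

- **(M1)** $\operatorname{Mod}(E,E')$ is a fixed increasing homeomorphism of $(0,\infty)$ applied to $\chi(E,E')$.
- **(M2)** If every curve of one family contains a curve of a second family, then the modulus of the first is at most that of the second.
- **(M3)** A family of concentric circular arcs, with one arc of angle at most $\beta$ for each radius in $(r_1,r_2)$, has modulus at least $\beta^{-1}\log(r_2/r_1)$.
- **(M4)** A $c$-bi-Lipschitz map changes moduli by a factor of at most $c^2$.

Write $\Omega_j=\Omega^-$ for odd $j$ and $\Omega_j=\Omega^+$ for even $j$. Thus $\Omega_j$ contains $R_j$, and $\Omega_{j+1}$ contains $L_j$. Put
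$$
\Lambda_j(E,E')=\log\chi_{\Omega_j}(E,E')-\log\chi_{\Omega_{j+1}}(E,E'),
$$
and define
$$
e_j=\Lambda_j(O_j,I_j)\quad(1\le j<p),\qquad f_j=\Lambda_j(O_{j-1},I_j),\quad f_j^*=\Lambda_j(O_j,I_{j-1})\quad(1\le j\le p).
$$
We write $e=(e_j)$ and $f=(f_j)$. These are the two blocks of period conditions.

**Lemma 5.**

*(a) The functions $e_j,f_j,f_j^*$ are continuous in the parameters $a_i,b_i$.*

*(b) If $e=0$ and $f=0$, then the hypothesis of Lemma 4 holds.*

*(c) If $e=0$, then $f_j^*=-f_j$ for all $j$.*

*Proof.* (a) Use oblique coordinates along $1$ and $\omega$. Cut each piece by the coordinate lines through its corners and through the endpoints of its gluing segments. This divides it into products of intervals, in a pattern independent of the parameters.

To compare two sets of parameters, map bounded intervals affinely and unbounded ones by translation. The resulting maps agree on the gluing segments and preserve the marked points. Their bi-Lipschitz constants tend to $1$ as one set of parameters tends to the other. Apply (M4) and (M1).

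(b) Uniformize $\Omega^+$ conformally and $\Omega^-$ anticonformally so that the positions of $\hat P_0,\hat P_1,\hat H_1$ agree. Among four cyclically ordered points, any one is determined by the other three and $\chi$.

Suppose the marked points agree up to index $j$. Then $f_j=0$ shows that the two positions of $\hat H_{j+1}$ agree. If $j<p$, then $e_j=0$ shows the same for $\hat P_{j+1}$. Induction proves (b).

(c) Uniformize either polygon by the unit disc. Write $|xy|$ for the distance between the images of marked points $x$ and $y$, and set
$$
Y_j=\frac{|\hat P_j\hat P_{j+1}|\,|\hat H_j\hat H_{j+1}|}{|\hat P_j\hat H_{j+1}|\,|\hat P_{j+1}\hat H_j|}\qquad(0\le j\le p).
$$
Then $Y_0=Y_p=1$. For $1\le j<p$, Ptolemy's identity gives $Y_j=\chi(O_j,I_j)/(1+\chi(O_j,I_j))$. So if $e=0$, every $Y_j$ is the same for the two polygons. Finally,
$$
\chi(O_{j-1},I_j)\,\chi(O_j,I_{j-1})
=\frac{|\hat P_{j-1}\hat P_j|\,|\hat H_j\hat H_{j+1}|}{|\hat P_{j-1}\hat H_j|\,|\hat P_j\hat H_{j+1}|}\cdot
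\frac{|\hat P_j\hat P_{j+1}|\,|\hat H_{j-1}\hat H_j|}{|\hat P_j\hat H_{j-1}|\,|\hat P_{j+1}\hat H_j|}
=Y_{j-1}Y_j .
$$
Hence $f_j+f_j^*=0$. ∎

**Reversal.** Reading the chain of parallelograms backwards gives a configuration congruent to the one with parameters $a_j'=b_{p+1-j}$ and $b_j'=a_{p+1-j}$. The pieces of index $j$ become those of index $p+1-j$, and the sides $O_j,I_j$ become $O_{p-j},I_{p-j}$. Therefore
$$
e_j'=-e_{p-j},\qquad f_j'=f^*_{p+1-j}. \tag{7}
$$

## 5. Two estimates

**Lemma 6.** *There is a constant $C=C(p,k)$ such that, for $1\le j<p$ and $t=a_{j+1}/a_j$,*
$$
\frac{\log t}{\pi\alpha}\ \le\ \operatorname{Mod}_{\Omega_j}(O_j,I_j)\ \le\ C(1+t)^2 .
$$
*The same bounds hold for $\operatorname{Mod}_{\Omega_{j+1}}(O_j,I_j)$ with $t=b_j/b_{j+1}$.*

*Proof.* In $\Omega_j$, the side $O_j$ is the ray in $L_{j+1}$ from $P_j$ in direction $-d_{j-1}$, and $I_j=[H_j,Q_j]\cup[Q_j,H_{j+1}]$.

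For the lower bound we may assume $t>1$. The circular arcs in $S_j^+$ centred at $Q_j$, with radii between $a_j$ and $a_{j+1}$, join $O_j$ to $I_j$. Apply (M3).

For the upper bound, let $D\subset\mathbb C$ be the disc with centre $Q_j$ and radius $r=2(a_j+a_{j+1})$. Take the metric that is Euclidean on the part of $\Omega_j$ developing into $D$, and zero elsewhere. There are at most $p+2$ pieces, so its area is at most $(p+2)\pi r^2$.

A curve from $O_j$ to $I_j$ must meet $[P_j,Q_j]\cup[Q_j,H_{j+1}]$, which lies within $r/2$ of $Q_j$. If the developed curve leaves $D$, its length in our metric is therefore at least $r/2\ge a_j$. Otherwise its length is at least the distance from $O_j$ to the line of $I_j$, which is $a_j\sin\pi\alpha$. This gives the upper bound with $C=4\pi(p+2)/\sin^2\pi\alpha$.

The last statement follows by reversal. ∎

**Lemma 7.** *Fix $1\le j\le p$. Consider a sequence of parameters with $b_j/a_j\to\infty$. If $j<p$, assume also that $a_{j+1}/a_j\to\infty$ and $b_j/b_{j+1}\to\infty$. Then*
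$$
\liminf f_j\ \ge\ \log\frac{1+\alpha}{1-\alpha}>0 .
$$

*Proof.* Write $a=a_j$ and $b=b_j$. We compare the two polygons with their subdomains
$$
K=S_j^-\cup R_j\cup S_j^+\subset\Omega_j,\qquad L=L_j\subset\Omega_{j+1}.
$$
These are the two polygons of the Costa case $p=1$.

*Step 1: reduction to $K$ and $L$.* The sides $O_{j-1}$ and $I_j$ of $\Omega_j$ lie in $\partial K$. By (M1) and (M2),
$$
\chi_{\Omega_j}(O_{j-1},I_j)\ge\chi_K(O_{j-1},I_j). \tag{8}
$$

In $\partial L$, let $E$ be the ray starting at $Q_{j-1}$. Let $E'=[H_j,Q_j]\cup[Q_j,P_{j+1}]$, omitting the second segment if $j=p$. The piece $L$ is attached to the rest of $\Omega_{j+1}$ only along subsets of $E$ and $E'$.

A curve in $\Omega_{j+1}$ from $O_{j-1}\subset E$ to $I_j$ must meet $E'$. Take its first visit to $E'$ and its last visit to $E$ before that. The subcurve between these two visits lies in $L$. Hence
$$
\chi_{\Omega_{j+1}}(O_{j-1},I_j)\le\chi_L(E,E'). \tag{9}
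$$

Uniformize each of $K$ and $L$ by $\mathbb H$, conformally or anticonformally. Arrange that the points $-\varepsilon,0,1,\infty$ correspond to
$$
H_j,\ \infty^-,\ P_j,\ \infty^+\quad\text{in }K,\qquad\qquad H_j,\ Q_{j-1},\ \infty,\ Q_j\quad\text{in }L .
$$
Here $\infty^\pm$ is the infinity of $S_j^\pm$, and $\varepsilon>0$ depends on the domain.

In both cases $\varepsilon\to0$. Indeed, consider circular arcs with radii between $a$ and $b\sin\pi\alpha$, centred at $P_j$ in $K$ and at $H_j$ in $L$. Starting on $[H_j,Q_j]$, such an arc runs inside the domain until it reaches the side corresponding to $[0,1]$. By (M3) and (M1),
$$1/\varepsilon=\chi([0,1],[-\infty,-\varepsilon])\to\infty .$$

In each of the next two steps we rescale the domain so that its Schwarz–Christoffel constant is $1$. This does not change ratios of lengths.

*Step 2: the domain $K$.* Up to an isometry, the developing map $\Phi$ satisfies
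$$
\Phi'(x)=x^{-1-\alpha}(x+\varepsilon)^{\alpha-1}(1-x)^{1+\alpha}.
$$
For $\varepsilon<|x|<1$ this equals $x^{-2}(1+\varepsilon/x)^{\alpha-1}(1-x)^{1+\alpha}$. That is a Laurent series with real coefficients, and its residue tends to $-(1+\alpha)$.

The images of $(0,1)$ and $(-\infty,-\varepsilon)$ lie on parallel lines at distance $a\sin\pi\alpha$. Integrating over the semicircle $|x|=\frac12$ and taking imaginary parts gives
$$
a\sin\pi\alpha\to\pi(1+\alpha).
$$

Integrating over $|x|=1$ shows that $\Phi(-1)$ stays at bounded distance from $P_j=\Phi(1)$, and hence from $Q_j$. By dominated convergence,
$$
\varepsilon\,|\Phi(-1)-\Phi(-\varepsilon)|=\int_1^{1/\varepsilon}t^{-1-\alpha}(t-1)^{\alpha-1}(1+\varepsilon t)^{1+\alpha}\,dt\ \longrightarrow\ \frac1\alpha .
$$
Thus $b=|Q_j-H_j|\sim1/(\alpha\varepsilon)$.

The side $I_j$ corresponds to an interval $[-T,-\varepsilon]$, with $T=\infty$ if $j=p$. If $j<p$, the point $\Phi(-T)=H_{j+1}$ lies beyond $Q_j$ at distance $a_{j+1}$. This distance tends to infinity, because $a_{j+1}/a\to\infty$. For every fixed $T_0\ge1$, the point $\Phi(-T_0)$ stays at bounded distance from $Q_j$. So $T\to\infty$, and
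$$
\chi_K(O_{j-1},I_j)=\frac{T-\varepsilon}{\varepsilon(T+1)}\sim\frac1\varepsilon\sim\frac{\pi\alpha(1+\alpha)}{\sin\pi\alpha}\cdot\frac ba. \tag{10}
$$

*Step 3: the domain $L$.* Now
$$
\Phi'(x)=x^{\alpha-1}(x+\varepsilon)^{1-\alpha}(1-x)^{-1-\alpha}.
$$
The two finite sides have lengths
$$
a=\varepsilon\int_0^1t^{\alpha-1}(1-t)^{1-\alpha}(1+\varepsilon t)^{-1-\alpha}\,dt\ \sim\ \varepsilon\,\frac{\pi(1-\alpha)}{\sin\pi\alpha},
$$
$$
b=\int_\varepsilon^\infty(1-\varepsilon/t)^{1-\alpha}(1+t)^{-1-\alpha}\,dt\ \longrightarrow\ \frac1\alpha .
$$

The arc $E$ corresponds to $[0,1]$. The arc $E'$ corresponds to $[T,\infty]\cup[-\infty,-\varepsilon]$ for some $T>1$, with $T=\infty$ if $j=p$. If $j<p$, then
$$
b_{j+1}=\int_T^\infty|\Phi'(x)|\,dx\ \ge\ \frac{(T-1)^{-\alpha}}{\alpha}.
$$
Since $b_{j+1}/b\to0$, again $T\to\infty$. Hence
$$
\chi_L(E,E')=\frac{T+\varepsilon}{\varepsilon(T-1)}\sim\frac1\varepsilon\sim\frac{\pi\alpha(1-\alpha)}{\sin\pi\alpha}\cdot\frac ba. \tag{11}
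$$

The lemma follows from (8)–(11). ∎

## 6. Solution of the period problem

Normalize $a_1=1$. The numbers
$$
\xi_j=\log\frac{a_{j+1}}{a_j}\quad(1\le j<p),\qquad \rho_j=\log\frac{b_j}{a_j}\quad(1\le j\le p)
$$
identify the parameter space with $\mathbb R^{2p-1}$. For $j<p$ put
$$
\eta_j=\log\frac{b_j}{b_{j+1}}=\rho_j-\rho_{j+1}-\xi_j .
$$
We first determine signs of $f$ on the zero set of $e$.

**Lemma 8.** *There is $\kappa>0$ such that the following hold for $1\le j\le p$ at every point where $e=0$.*

*(i) If $\rho_j\ge\kappa$, and also $\rho_j-\rho_{j+1}\ge\kappa$ when $j<p$, then $f_j>0$.*

*(ii) If $\rho_j\le-\kappa$, and also $\rho_{j-1}-\rho_j\ge\kappa$ when $j>1$, then $f_j<0$.*

*Proof.* Suppose (i) fails for every $\kappa$. Then, for some fixed $j$, there is a sequence with $e=0$, $f_j\le0$ and $\rho_j\to\infty$. If $j<p$, it also satisfies $\xi_j+\eta_j\to\infty$.

In that case, pass to a subsequence along which one of $\xi_j,\eta_j$ tends to $+\infty$. Since $e_j=0$, the two moduli in Lemma 6 are equal. One of the lower bounds shows that this common modulus tends to infinity. The upper bounds then force both $\xi_j$ and $\eta_j$ to tend to $+\infty$.

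So the hypotheses of Lemma 7 hold, whether $j<p$ or $j=p$. This contradicts $f_j\le0$ and proves (i).

Under the hypotheses of (ii), apply (i) to the reversed chain. By (7) we get $f_j^*>0$, and Lemma 5(c) gives $f_j<0$. ∎

**Proof of Theorem A.** With $\kappa$ as in Lemma 8, consider the box
$$
\mathcal B=\big\{(\xi,\rho):\ |\xi_j|\le\tau\ \ (1\le j<p),\quad -j\kappa\le\rho_j\le(p+1-j)\kappa\ \ (1\le j\le p)\big\}.
$$
On $\mathcal B$ we have $|\xi_j+\eta_j|\le2p\kappa$. So $\xi_j=\tau$ implies $\eta_j\le2p\kappa-\tau$, and $\xi_j=-\tau$ implies $\eta_j\ge\tau-2p\kappa$. By Lemma 6 and (M1), we can fix $\tau$ so large that
$$
e_j>0\ \text{ on the face }\xi_j=\tau,\qquad e_j<0\ \text{ on the face }\xi_j=-\tau. \tag{12}
$$

On the upper face $\rho_j=(p+1-j)\kappa$, the inequalities assumed in Lemma 8(i) hold. On the lower face $\rho_j=-j\kappa$, those assumed in Lemma 8(ii) hold. Hence, at points of $\mathcal B$ where $e=0$,
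$$
f_j>0\ \text{ on the upper }\rho_j\text{-face},\qquad f_j<0\ \text{ on the lower }\rho_j\text{-face}. \tag{13}
$$

We finish with a variant of the Poincaré–Miranda argument. Let $\Pi$ be the nearest-point projection onto $\mathcal B$. By Lemma 5(a) and Brouwer's theorem, the map
$$
(\xi,\rho)\longmapsto\Pi(\xi-e,\ \rho-f)
$$
has a fixed point in $\mathcal B$. At that point, each component of $(e,f)$ is $\le0$ if the corresponding coordinate is at its upper bound. It is $\ge0$ if the coordinate is at its lower bound, and it vanishes otherwise.

By (12), no $\xi_j$ is at a bound, so $e=0$. Then (13) applies and shows that no $\rho_j$ is at a bound, so $f=0$.

Lemmas 5(b) and 4 now give a solution of (P) with $q=p$. By Proposition 1, the resulting surface has finite total curvature, genus $(k-1)p$, two catenoidal ends and $p$ planar ends. It is invariant under $\Gamma$ by construction, and it is properly embedded by Theorem B. ∎

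## References

[A] L. V. Ahlfors, *Conformal Invariants*, McGraw-Hill, 1973, Chapter 4.

[C] C. Costa, Example of a complete minimal immersion in $\mathbb R^3$ of genus one and three embedded ends, *Bol. Soc. Brasil. Mat.* 15 (1984), 47–54.

[HM] D. Hoffman and W. H. Meeks III, Embedded minimal surfaces of finite topology, *Ann. of Math.* 131 (1990), 1–34.

[K] N. Kapouleas, Complete embedded minimal surfaces of finite total curvature, *J. Differential Geom.* 47 (1997), 95–169.

[LV] O. Lehto and K. I. Virtanen, *Quasiconformal Mappings in the Plane*, 2nd ed., Springer, 1973.

[MPR] W. H. Meeks III, J. Pérez and A. Ros, Bounds on the topology and index of minimal surfaces, *Acta Math.* 223 (2019), 113–149.

[SR] P. Simões and V. Ramos Batista, Triply periodic minimal surfaces which converge to the Hoffman–Wohlgemuth example, arXiv:0806.3088.

[T] M. Traizet, An embedded minimal surface with no symmetries, *J. Differential Geom.* 60 (2002), 103–153.

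[W] M. Wohlgemuth, Minimal surfaces of higher genus with finite total curvature, *Arch. Rational Mech. Anal.* 137 (1997), 1–25.

[WW] M. Weber and M. Wolf, Teichmüller theory and handle addition for minimal surfaces, *Ann. of Math.* 156 (2002), 713–795.
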